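\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\area}{ar}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}

\title[Arnold diffusion for coupled standard maps]{Arnold Diffusion for Weakly Coupled Standard Maps}
\author{Claude}
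\date{Autonomous unpublished manuscript}
\keywords{Arnold diffusion, Froeschl\'e map, standard map, diffusion time,
Hamiltonian lattices}

\begin{document}
\begin{abstract}
We prove Arnold diffusion for the Froeschl\'e map, for all nonzero
kick strengths and every sufficiently small coupling $c\neq0$.
The two momenta can follow any prescribed walk on the integer lattice,
and each step takes time $O(1/|c|)$.
This order is optimal when a kick strength is small.
No genericity assumption is made, and neither standard map is assumed
to be nearly integrable or strongly chaotic.
The result holds for every trigonometric polynomial coupling that
satisfies an explicit condition on its Fourier coefficients.
It extends to finite and infinite networks of standard maps, with
constants independent of the size of the network.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

The invariant circles of a standard map with a small kick confine the
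momentum of every orbit. When two standard maps are coupled, invariant
tori no longer separate the phase space. One expects that an
arbitrarily weak coupling lets the momenta travel arbitrarily far.
This is the instability discovered by Arnold~\cite{Arnold}.

Froeschl\'e~\cite{Froeschle} introduced the coupled map in the early
1970s. It became a basic model for numerical work on Arnold diffusion;
see, for example, \cite{KanekoBagley,WLL}. The rigorous results known
to us assume that one kick is very strong, or that one factor is
integrable, or they replace the given coupling by a generic
perturbation.

We prove diffusion for the Froeschl\'e map itself, for all nonzero kick
strengths and all sufficiently weak couplings. We also obtain the
optimal order of its speed. The same proof treats an explicit open
dense class of trigonometric polynomial couplings, and networks with
any number of rotors.

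\subsection{Setting and diffusion for two rotors}

Let $\T=\R/\Z$ and
\[
 s(x)=\frac{\sin2\pi x}{2\pi}.
\]
Let $W(x,y)$ be a real trigonometric polynomial on $\T^2$. For
$a,b,c\in\R$, consider the exact symplectic map of $\T^2\times\R^2$
given by
\begin{equation}\label{eq:map}
 \begin{aligned}
 p'&=p+a\,s(x)+c\,\partial_xW(x,y),&\qquad x'&=x+p',\\
 q'&=q+b\,s(y)+c\,\partial_yW(x,y),& y'&=y+q'.
 \end{aligned}
\end{equation}
For $c=0$, it is the product of the standard maps with kick strengths
$a$ and $b$. The \emph{Froeschl\'e map} is the case
\begin{equation}\label{eq:froeschle}
 W(x,y)=-\frac{\cos2\pi(x+y)}{4\pi^2}.
\end{equation}
We write $P_n=(p_n,q_n)$ for the momentum of an orbit at time $n$, and
$|\cdot|_\infty$ for the maximum norm.

\begin{definition*}[Admissible couplings]
A function on $\T^2$ is \emph{separable} if it is the sum of a function
of $x$ and a function of $y$. A real trigonometric polynomial $W$ is
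\emph{admissible} if $W(x,y)+W(x,-y)$ is not separable.
We put $W^*(x,y)=W(y,x)$.
\end{definition*}

In terms of Fourier coefficients, $W$ is admissible if and only if
$\widehat W_{k,l}+\widehat W_{k,-l}\neq0$ for some $k,l\neq0$.
Both $W$ and $W^*$ are admissible as soon as
$|\widehat W_{k,l}|\neq|\widehat W_{k,-l}|$ for one such pair. This
covers~\eqref{eq:froeschle} and every coupling
$\cos2\pi(kx+ly+\varphi)$ with $kl\neq0$.

\begin{theorem}\label{thm:two}
Let $a,b\neq0$, and suppose that $W$ and $W^*$ are admissible.
For every $\varepsilon>0$, there are $c_0,C>0$ with the following
property. If $0<|c|\leq c_0$, there is a positive integer
\[
 \tau\leq\frac{C}{|c|}
\]
such that, for every sequence $(k_\ell)_{\ell\in\Z}$ in $\Z^2$ with
$|k_{\ell+1}-k_\ell|_\infty\leq1$, the map~\eqref{eq:map} has an orbit
satisfying
\begin{equation}\label{eq:walk}
 |P_{\ell\tau}-k_\ell|_\infty\leq\varepsilon\qquad(\ell\in\Z).
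\end{equation}
\end{theorem}

The map is periodic in both momenta. Thus each nonzero step of the walk
crosses a full period of a standard map, with all its invariant circles
and resonances.

\begin{corollary}\label{cor:acceleration}
Fix $\varepsilon$ in Theorem~\ref{thm:two}, and let $0<|c|\leq c_0$.
Every $v\in\R^2$ with $|v|_\infty\leq|c|/C$ is the mean acceleration of
an orbit. More precisely, some orbit satisfies $P_n=nv+O(1)$ as
$n\to\pm\infty$.
\end{corollary}

The mechanism is the stochastic pump of Tennyson, Lieberman, and
Lichtenberg~\cite{TLL}. One rotor moves in its chaotic layer and drives
the other. Easton, Meiss, and Roberts~\cite{EMR} proved the existence
of drift orbits when the driving rotor is close to the anti-integrable
limit, that is, when its kick is large. Capi\'nski, Gonzalez, Marco,
and Mireles James~\cite{CGMM} gave a computer-assisted proof of drift
for a standard map coupled to an integrable twist map.

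Moeckel~\cite{Moeckel} and Le Calvez~\cite{LeCalvez} showed that common
invariant circles are the only obstruction to drift for a family of
exact twist maps. Gelfreich and Turaev~\cite{GT} developed this
principle into a theorem on generic analytic perturbations. Their
result applies to the product of two standard maps when one kick
strength is sufficiently large relative to the other. They point out
that it does not describe the perturbations for which drift occurs.
Theorem~\ref{thm:two} gives an explicit condition on the coupling,
needs no relation between $a$ and $b$, and controls both momenta.

\subsection{Networks of standard maps}

Let $I$ be a finite or countable simple graph. We write $i\sim j$ for
adjacent vertices. Each vertex carries a kick strength $a_i$, and each
edge carries couplings $W_{ij}$ and $W_{ji}=W_{ij}^*$. With
\[
 \Delta x_n=x_{n+1}-2x_n+x_{n-1},\qquad p_n=x_n-x_{n-1},
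\]
the equations of motion for the lifted angles are
\begin{equation}\label{eq:network}
 \Delta x^i_n=a_i\,s(x^i_n)
 +c\sum_{j\sim i}\partial_xW_{ij}(x^i_n,x^j_n)
 \qquad(i\in I,\ n\in\Z).
\end{equation}
A graph with one edge gives~\eqref{eq:map}.

\begin{theorem}\label{thm:network}
Let $\mathcal A$ be a finite set of nonzero real numbers, and let
$\mathcal W$ be a finite set of real trigonometric polynomials on
$\T^2$. Let $D\geq1$ and $\varepsilon>0$. There are $c_0,C>0$ such
that, for $0<|c|\leq c_0$, some positive integer $\tau\leq C/|c|$ has
the following property.

Suppose that all degrees in $I$ are at most $D$, that
$a_i\in\mathcal A$ and $W_{ij}\in\mathcal W$, and that every vertex $i$
has a neighbor $j$ for which $W_{ij}$ is admissible. Let $k^i_\ell$ be
integers with $|k^i_{\ell+1}-k^i_\ell|\leq1$. Then
\eqref{eq:network} has a solution with
\[
 |p^i_{\ell\tau}-k^i_\ell|\leq\varepsilon\qquad(i\in I,\ \ell\in\Z).
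\]
\end{theorem}

The constants do not depend on the graph. For instance, take identical
standard maps on $\Z^d$ with the nearest-neighbor coupling
$\cos2\pi(x-y)$. Then all rotors can be accelerated simultaneously, at
independently prescribed rates of size up to $|c|/C$.

Kaloshin, Levi, and Saprykina~\cite{KLS} and Giuliani and
Guardia~\cite{GG} proved diffusion in lattices of pendula with
specially constructed interactions. Their orbits carry a finite amount
of energy along a path of sites. In Theorem~\ref{thm:network}, the
interaction is given and every site follows its own itinerary.

\subsection{The speed of diffusion}

The next statement is a consequence of KAM theory. It shows that the
order of $\tau$ in Theorem~\ref{thm:two} cannot be improved.

\begin{theorem}\label{thm:speed}
There are absolute constants $a_0,C_1>0$ such that, if $|a|\leq a_0$,
every orbit of~\eqref{eq:map} satisfies
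\[
 |p_n-p_0|\leq2+C_1\|\partial_xW\|_\infty\,|c|\,|n|\qquad(n\in\Z).
\]
\end{theorem}

Thus, for the Froeschl\'e map with $0<|a|\leq a_0$ and $b\neq0$, the
largest mean acceleration of the first rotor has exact order $|c|$ as
$c\to0$.

For perturbations of size $c$ of a pendulum and an integrable rotor,
the optimal diffusion time has order $|c|^{-1}\log|c|^{-1}$; see Berti,
Biasco, and Bolle~\cite{BBB} and Treschev~\cite{Treschev}. The
logarithm disappears when the unperturbed system has transverse
homoclinic orbits; see Capi\'nski and Gidea~\cite{CG}. In these works,
the drifting quantity is a first integral of the unperturbed system.
Here we have no action--angle coordinates for the driven rotor. The
orbit must cross all its zones of instability and all its invariant
circles, whatever their regularity.

\subsection{Relation to Arnold's conjecture}

Arnold conjectured that diffusion occurs for generic nearly integrable
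systems. For convex systems of finite smoothness, we refer to Kaloshin
and Zhang~\cite{KZ}. A recent preprint of Gulkanov~\cite{Gulkanov}
treats generic analytic systems. Genericity theorems do not decide
whether a given map is unstable.

As in Arnold's example, our parameters are chosen in order. The kick
strengths are fixed first, and they may be arbitrarily small. The
threshold $c_0$ depends on them and is obtained by compactness. We make
no claim about the regime in which $a$, $b$, and $c$ tend to zero at
comparable rates.

Some condition on $W$ is necessary, since a separable coupling leaves
the rotors independent. We do not know whether admissibility can be
weakened to non-separability.

\subsection{Outline of the proofs}

We obtain orbits between ordered subsolutions and supersolutions.
The driving rotor performs a sequence of homoclinic excursions, which
we call kinks. We first prove that no invariant circle of the driven
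rotor makes the Melnikov functions of all kinks constant. Otherwise, a
convolution equation would force an algebraic relation that
contradicts a theorem of Ax.

We then consider the set of states that supersolutions of the driven
rotor can reach. If its boundary folds, its area grows. If the boundary
does not fold, a suitable kink displaces it, and the area grows again.
In both cases, the gain is at least a constant times $|c|$ in a bounded
time. This gives the time estimate without any study of individual
resonances.

The lemmas are collected in Section~\ref{sec:preliminaries}.
Theorems~\ref{thm:two}, \ref{thm:network}, and~\ref{thm:speed} are
proved in Sections~\ref{sec:two}, \ref{sec:network},
and~\ref{sec:speed}, respectively.

\section{Preliminaries}\label{sec:preliminaries}

Adding $1/2$ to an angle changes the sign of its kick strength and
preserves admissibility. In this section, all kick strengths are
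therefore taken to be positive.

\subsection{Corridors}

Subsolutions and supersolutions were used for twist maps by
Angenent~\cite{Angenent}. We need a version for systems. It requires no
monotonicity of the interaction.

\begin{lemma}\label{lem:comparison}
Let $I$ be finite or countable. For $i\in I$, let
$\mathcal F^i:\R^I\to\R$ be a continuous function of finitely many
coordinates. Let $\underline x\leq\overline x$ be elements of
$\R^{I\times\Z}$. Suppose that, for all $i,n$ and all $\xi\in\R^I$ with
$\underline x_n\leq\xi\leq\overline x_n$,
\begin{equation}\label{eq:comparison}
 \xi^i=\overline x^i_n\ \Longrightarrow\
 \Delta\overline x^i_n\leq\mathcal F^i(\xi),\qquad
 \xi^i=\underline x^i_n\ \Longrightarrow\
 \Delta\underline x^i_n\geq\mathcal F^i(\xi).
\end{equation}
Then the system $\Delta x^i_n=\mathcal F^i(x_n)$ has a solution with
$\underline x\leq x\leq\overline x$.
\end{lemma}

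\begin{proof}
The product of the intervals $[\underline x^i_n,\overline x^i_n]$ is
compact and convex. Map it to itself by sending each coordinate $x^i_n$
to the point of its interval nearest to
$x^i_n+\Delta x^i_n-\mathcal F^i(x_n)$. The Schauder--Tychonoff theorem
gives a fixed point $x$. If $\Delta x^i_n>\mathcal F^i(x_n)$, then
$x^i_n=\overline x^i_n$. Hence
$\Delta x^i_n\leq\Delta\overline x^i_n\leq\mathcal F^i(x_n)$, a
contradiction. The opposite inequality is excluded in the same way.
\end{proof}

\begin{definition}
A \emph{corridor for $b$ with margin $\eta>0$} is a pair of real
sequences $\underline y_n<\overline y_n$ such that
\[
 \Delta\overline y_n\leq b\,s(\overline y_n)-\eta,\qquad
 \Delta\underline y_n\geq b\,s(\underline y_n)+\eta\qquad(n\in\Z).
\]
\end{definition}

An \emph{integer line} is a sequence $\lambda_n=kn+m$ with $k,m\in\Z$.
Corridors are preserved by shifts and reversal of time, and by the
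addition of an integer line. We have $s'\geq1/2$ within distance $1/6$
of $\Z$. Thus, for $0<\delta\leq1/6$, the pair
$(\lambda-\delta,\lambda+\delta)$ is a corridor with margin
$b\delta/2$. We call it the \emph{rest corridor} about $\lambda$.

\subsection{Kinks}

Fix $b>0$. The action of a sequence $y\in\R^\Z$ is
\[
 \mathcal S(y)=\sum_{n\in\Z}\Bigl[\frac12(y_{n+1}-y_n)^2
 +\frac b{4\pi^2}(1-\cos2\pi y_n)\Bigr].
\]
We write $\partial_n\mathcal S(y)=b\,s(y_n)-\Delta y_n$, also when the
action is infinite.

\begin{definition}
A \emph{kink for $b$} is a sequence $\gamma$ of finite action that
tends to $0$ as $n\to-\infty$, tends to a nonzero integer as
$n\to+\infty$, and minimizes $\mathcal S$ in some ball about $\gamma$
for the supremum norm.
\end{definition}

A kink solves $\Delta y_n=b\,s(y_n)$. The points
$(\gamma_n,\gamma_n-\gamma_{n-1})$ form an orbit of the lifted standard
map that connects two hyperbolic fixed points. In particular, a kink
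converges exponentially at both ends. If $\gamma$ is a kink, so are
$-\gamma$ and all time shifts of $\gamma$.

Aubry--Mather theory gives an increasing sequence that minimizes
$\mathcal S$ among the sequences with limits $0$ and $1$;
see~\cite[Section~5]{Bangert}. We fix one and call it the \emph{basic
kink}.

We do not need kinks to be transverse. It is enough that they are
isolated. This follows from Ushiki's theorem~\cite{Ushiki}, whose
argument we recall.

\begin{lemma}\label{lem:isolated}
Every kink is isolated, for the supremum norm, among the solutions of
$\Delta y_n=b\,s(y_n)$.
\end{lemma}

\begin{proof}
Let $\gamma$ have limits $0$ and $m$. A solution uniformly close to
$\gamma$ lies on the local unstable curve of $(0,0)$ at a fixed
negative time, and on the local stable curve of $(m,0)$ at a fixed
positive time. These curves are analytic. If $\gamma$ is not isolated,
the corresponding global curves therefore share an arc.

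The lifted standard map extends to a holomorphic automorphism of
$\CC^2$. The complexifications of the two curves are injectively
immersed copies of $\CC$. Glue these copies along the open set on which
their germs coincide. By the identity theorem, the result is Hausdorff.
It is a connected Riemann surface that properly contains a copy of
$\CC$, because $(m,0)$ is not on the unstable curve of $(0,0)$. Such a
surface is the Riemann sphere. But the sphere has no nonconstant
holomorphic map to $\CC^2$.
\end{proof}

\begin{lemma}\label{lem:thin}
Let $\gamma$ be a kink with limits $0$ and $m$, and let $\theta>0$.
There are numbers $e_n>0$ with $\sum_ne_n\leq\theta$ such that the
following holds for all sufficiently small $\delta>0$. Put
$L=\lceil\delta^{-1/2}\rceil$. There is a corridor
$(\underline\gamma,\overline\gamma)$ with margin $b\delta/4$ such that
\begin{equation}\label{eq:thin}
 \gamma_n-2\delta-e_n\leq\underline\gamma_n\leq\gamma_n
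 \leq\overline\gamma_n\leq\gamma_n+2\delta+e_n.
\end{equation}
It equals $(-\delta,\delta)$ for $n\leq-L$ and $(m-\delta,m+\delta)$
for $n\geq L$.
\end{lemma}

\begin{proof}
Choose $N$ such that $\dist(\gamma_n,\Z)\leq1/24$ for $|n|\geq N$.
Choose $0<\rho<1$ with $\rho+\rho^{-1}-2\leq b/2$, and put
$e_n=\beta\rho^{|n|}$. Then $\Delta e_n\leq be_n/2$. Take
$0<\beta\leq1/24$ so small that $\sum e_n\leq\theta$ and that $\gamma$
is the only minimizer of $\mathcal S$ on
\[
 Y=\{\gamma+u:0\leq u_n\leq e_n\text{ for all }n\}.
\]
This is possible by Lemma~\ref{lem:isolated}. Indeed, for small
$\beta$, any other minimizer would minimize $\mathcal S$ in an open
ball, and so would be a solution.

The set $Y$ is compact in the product topology, and $\mathcal S$ is
continuous on it. Let $y=\gamma+u$ minimize
$\mathcal S(y)-t\sum_{|n|<N}y_n$ on $Y$. These minimizers tend to
$\gamma$ as $t\to0$. Fix $t>0$ such that $u_n<e_n$ for $|n|<N$.
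Increasing one coordinate shows that $\partial_n\mathcal S(y)\geq t$
for $|n|<N$. It also shows that $\partial_n\mathcal S(y)\geq0$ if
$|n|\geq N$ and $u_n<e_n$. If $|n|\geq N$ and $u_n=e_n$, then
\[
 \partial_n\mathcal S(y)
 =b\bigl(s(\gamma_n+e_n)-s(\gamma_n)\bigr)-\Delta u_n
 \geq\frac b2e_n-\Delta e_n\geq0.
\]
For $\delta\leq\min\{1/24,t/(2b)\}$, it follows that
\[
 \partial_n\mathcal S(y+\delta)\geq\frac{b\delta}2\qquad(n\in\Z).
\]
Here we use $|s'|\leq1$ for $|n|<N$ and $s'\geq1/2$ for $|n|\geq N$.

Define $\overline\gamma$ by replacing the terms of $y+\delta$ with
$|n|\geq L$ by their limits $\delta$ and $m+\delta$. The change is
exponentially small in $L$, and hence is $o(\delta)$. For small
$\delta$, the sequence $\overline\gamma$ has margin $b\delta/4$, lies
strictly above $\gamma$, and satisfies~\eqref{eq:thin}. The same
construction for $-\gamma$ gives $-\underline\gamma$.
\end{proof}

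The next lemma shows that kinks detect all even functions. It reads a
normal form coefficient from orbits that spend a long time near the
saddle. This idea is used in inverse spectral problems for billiards;
see~\cite{DKL}.

\begin{lemma}\label{lem:detect}
Let $\psi\not\equiv0$ be an even real-analytic function on $\T$ with
$\psi(0)=0$. Then $\sum_n\psi(\gamma_n)\neq0$ for some kink $\gamma$.
\end{lemma}

\begin{proof}
\noindent\emph{Step 1. The normal form.}
By Moser's theorem~\cite{Moser}, near the saddle $(1,0)$ there are
analytic coordinates in which the standard map is
\[
 f(u,v)=\bigl(\Lambda(h)u,\Lambda(h)^{-1}v\bigr),\qquad
 h=uv,\quad\Lambda(0)>1.
\]
Expand
\[
 \psi(y)=\psi_0(h)+\sum_{k\geq1}
 \bigl(\psi_k(h)u^k+\psi_{-k}(h)v^k\bigr).
\]
The numbers $\Lambda(h)^{\pm k}-1$ are bounded away from zero for small
complex $h$. Dividing the terms with $k\geq1$ by them gives an analytic
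function $\chi$ such that, near the saddle,
\begin{equation}\label{eq:normal-form}
 \psi(y)=\psi_0(h)+\chi\circ f-\chi.
\end{equation}
The eigenvectors at the saddle are not vertical. Thus
$y-1=\alpha u+\beta v+O(u^2+v^2)$ with $\alpha\beta\neq0$. The function
$\psi$ vanishes to an even order $2r$ at $1$. Hence the coefficient of
$h^r$ in $\psi_0$ is a nonzero multiple of $(\alpha\beta)^r$. In
particular, $\psi_0\not\equiv0$.

\smallskip
\noindent\emph{Step 2. Double kinks.}
Let $\gamma$ be the basic kink. Use Lemmas~\ref{lem:isolated}
and~\ref{lem:thin} to fix a corridor that contains no solution other
than $\gamma$. Take $\delta$ so small that~\eqref{eq:normal-form}
applies to orbits in the rest corridor about $1$, and that half-orbits
in this rest corridor lie on the local invariant curves. For
$T\geq2L+3$, the pair
\[
 \underline y_n=\underline\gamma_n+\underline\gamma_{n-T}+\delta,\qquad
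 \overline y_n=\overline\gamma_n+\overline\gamma_{n-T}-\delta
\]
is a corridor. Let $y^T$ minimize $\mathcal S$ between $\underline y$
and $\overline y$. A minimizer exists by lower semicontinuity, and its
action is finite. If $y^T_n=\overline y_n$, then
$\partial_n\mathcal S(y^T)\geq\partial_n\mathcal S(\overline y)>0$,
which contradicts minimality. The lower boundary is not touched either.
Since $y^T$ has limits $0$ and $2$, it stays at a positive distance
from both boundaries. Thus $y^T$ is a kink.

Every pointwise limit of $y^T$ as $T\to\infty$ is a solution in the
corridor of $\gamma$. Hence $y^T_n\to\gamma_n$ for each $n$. Likewise,
$y^T_{T+n}\to1+\gamma_n$.

\smallskip
\noindent\emph{Step 3. The sum along a double kink.}
Put $N=L+1$ and $z_n=(y^T_n,y^T_n-y^T_{n-1})$. The point $z_{-N}$ lies
on the local unstable curve of $(0,0)$, and $z_{T+N}$ lies on the local
stable curve of $(2,0)$. Let $t_T$ and $t'_T$ be their analytic
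coordinates on these curves, centered at the limits given by Step~2.
The product $h$ has a constant value $h_T$ on $z_N,\ldots,z_{T-N}$.
Thus
\[
 h_T=h_-(t_T)=h_+(t'_T),
\]
where $h_\pm$ are analytic, independent of $T$, and vanish at zero.
Moreover,
\[
 \Lambda(h_T)^{T-2N}h_T=u(z_{T-N})\,v(z_N),
\]
and the right-hand side has a nonzero limit. Therefore $h_T\neq0$ for
large $T$, and
\begin{equation}\label{eq:log}
 T\sim\frac{\log(1/|h_T|)}{\log\Lambda(0)}.
\end{equation}
In particular, $h_\pm$ are nonconstant. Along a subsequence, $h_T$ has
constant sign, and $t_T$ and $t'_T$ are given by fixed convergent
Puiseux series in $|h_T|$.

The sums of $\psi(y^T_n)$ over $n<N$ and over $n\geq T-N$ are analytic
functions of $t_T$ and $t'_T$, since they converge exponentially on the
complex local invariant curves. By~\eqref{eq:normal-form},
\[
 \sum_n\psi(y^T_n)=\Sigma_-(t_T)+\Sigma_+(t'_T)+(T-2N)\psi_0(h_T),
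\]
with $\Sigma_\pm$ analytic and independent of $T$. Suppose that this
sum vanishes for all $T$. Along the subsequence, $T-2N$ is then a
quotient of two convergent Puiseux series in $|h_T|$. Such a quotient
is zero or is asymptotic to a constant times a power of $|h_T|$. This
contradicts~\eqref{eq:log}.
\end{proof}

\subsection{Melnikov functions on invariant graphs}\label{subsec:melnikov}

Fix $a,b>0$ and an admissible $W$. From now on, $f$ denotes the
standard map
\[
 f(x,p)=\bigl(x+p+a\,s(x),\ p+a\,s(x)\bigr)
\]
of $\T\times\R$. For a kink $\gamma$ for $b$, define
\begin{equation}\label{eq:melnikov}
 M_\gamma(z)=\sum_{n\in\Z}\bigl[W(x_n,\gamma_n)-W(x_n,0)\bigr],
 \qquad(x_n,p_n)=f^n(z).
\end{equation}
The series converges uniformly. Its sum is continuous and has period
one in $p$.

A \emph{graph} is the graph of a continuous function $\T\to\R$. A graph
$\Gamma$ is \emph{persistent} if $f^n(\Gamma)$ is a graph for every
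$n\in\Z$. Every invariant graph is persistent.

We use three facts from Aubry--Mather
theory~\cite[Sections~3--5]{Bangert}. A solution of
$\Delta x_n=a\,s(x_n)$ is \emph{minimal} if each of its finite segments
minimizes the action with fixed endpoints. First, every minimal
solution has a rotation number $\lim x_n/n$. Second, distinct minimal
solutions with the same irrational rotation number are strictly
ordered. Third, a minimal solution with rotation number $r/q$ is
asymptotic, as $n\to+\infty$, to a solution with $x_{n+q}=x_n+r$.

We also use the following theorem of Ax~\cite[Theorem~3]{Ax}.

\begin{theorem}\label{thm:ax}
Let $u_1,\ldots,u_d$, with $d\geq1$, be germs of holomorphic functions
of one variable. If they are linearly independent over $\mathbb Q$
modulo constants, then the field
$\CC(u_1,\ldots,u_d,e^{u_1},\ldots,e^{u_d})$ has transcendence degree
at least $d+1$ over $\CC$.
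\end{theorem}

\begin{lemma}\label{lem:nondegenerate}
For every persistent graph $\Gamma$, there is a kink $\gamma$ such that
$M_\gamma$ is not constant on $\Gamma$.
\end{lemma}

\begin{proof}
Suppose that every $M_\gamma$ is constant on $\Gamma$. Let $x_n(t)$ be
the lifted orbit that starts on $\Gamma$ with $x_0(t)=t$. Each $x_n$ is
an increasing homeomorphism of $\R$ with $x_n(t+1)=x_n(t)+1$.

\smallskip
\noindent\emph{Step 1. A convolution equation.}
Write
\[
 \frac{W(x,y)+W(x,-y)}2-W(x,0)=\sum_{l=1}^d\phi_l(x)\psi_l(y),\qquad
 \psi_l(y)=\cos2\pi ly-1.
\]
By admissibility, one of the trigonometric polynomials $\phi_l$ is
nonconstant. Call it $\phi$. By Lemma~\ref{lem:detect}, the vectors
$(\sum_n\psi_l(\gamma_n))_{l\leq d}$ span $\R^d$ as $\gamma$ runs over
all kinks. Choose kinks $\gamma^1,\ldots,\gamma^d$ that give a basis,
and put
\[
 \Psi_n=\bigl(\psi_l(\gamma^j_n)\bigr)_{j,l},\qquad
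 \Psi(\zeta)=\sum_n\Psi_n\zeta^n.
\]
This matrix is holomorphic near the unit circle, and
$\det\Psi(1)\neq0$. Thus the set $Z$ of zeros of $\det\Psi$ on the
circle is finite.

Fix $t$ and let $V_n=(\phi_l(x_n(t))-\phi_l(x_n(0)))_{l\leq d}$. Our
assumption, applied to all time shifts of $\pm\gamma^j$, gives
\[
 \sum_n\Psi_nV_{n+k}=0\qquad(k\in\Z).
\]
In other words, $\Psi(\mathsf S)V=0$, where $\mathsf S$ is the shift on
bounded sequences. Multiplying by the adjugate matrix shows that
$(\det\Psi)(\mathsf S)$ annihilates each component of $V$. The function
$\det\Psi$ is a polynomial with roots in $Z$, multiplied by a
holomorphic function without zeros on the circle. The second factor
gives an invertible operator. Hence each component of $V$ is a bounded
solution of a linear recurrence with characteristic roots in $Z$.
In particular,
\begin{equation}\label{eq:finite-spectrum}
 \phi(x_n(t))-\phi(x_n(0))=\sum_{\zeta\in Z}v_\zeta(t)\zeta^n
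 \qquad(n\in\Z).
\end{equation}
The coefficients $v_\zeta$ are continuous and periodic, since they
solve a Vandermonde system. Thus the functions $\phi\circ x_n$ are
uniformly equicontinuous. The oscillation of $\phi$ on intervals of any
given positive length is bounded away from zero. Therefore the maps
$x_n$, $n\in\Z$, are uniformly equicontinuous.

\smallskip
\noindent\emph{Step 2. Minimality.}
Let $w$ be a finite solution with the same endpoints as a segment of
$x(t)$. Let $t^*$ be the least number such that $w\leq x(t^*)$. If
$t^*>t$, the two solutions touch at an interior index. The equation
then forces them to touch at both adjacent indices, and eventually at
an endpoint. This is impossible. Thus $w\leq x(t)$, and similarly
$w\geq x(t)$. Since a minimizing segment exists and is a solution,
$x(t)$ is minimal. All these solutions have the same rotation number
$\omega$.

\smallskip
\noindent\emph{Step 3. Irrational rotation number.}
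Suppose that $\omega$ is irrational. Points of $\Gamma$ and $f(\Gamma)$
with the same angle give minimal solutions that have rotation number
$\omega$ and meet at time zero. They coincide, so $\Gamma$ is
invariant. The maps $x_n$ are now the iterates of $x_1$. Equicontinuity
excludes wandering intervals. Hence there is a lift $H$ of a circle
homeomorphism such that $x_n(H(\vartheta))=H(\vartheta+n\omega)$.

Subtract~\eqref{eq:finite-spectrum} at $t=H(\vartheta)$ and at
$t=H(\vartheta')$. Multiply by $e^{-2\pi ikn\omega}$ and average over
$n$. If $e^{2\pi ik\omega}\notin Z$, we get
\[
 \widehat{\phi\circ H}(k)
 \bigl(e^{2\pi ik\vartheta}-e^{2\pi ik\vartheta'}\bigr)=0.
\]
Thus $\phi\circ H$ is a trigonometric polynomial. Choose an interval on
which $\phi'(H(\vartheta+j\omega))\neq0$ for $j=0,\pm1$. There the
functions $H(\vartheta+j\omega)$ are analytic, and the functions
$e^{2\pi iH(\vartheta+j\omega)}$ are algebraic over
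$\CC(e^{2\pi i\vartheta})$. Consider the nonconstant function
\[
 u(\vartheta)=H(\vartheta+\omega)-2H(\vartheta)+H(\vartheta-\omega)
 =a\,s(H(\vartheta)).
\]
The second expression shows that $u$ is algebraic over
$\CC(e^{2\pi i\vartheta})$. The first shows the same for
$e^{2\pi iu}$. This contradicts Theorem~\ref{thm:ax}.

\smallskip
\noindent\emph{Step 4. Rational rotation number.}
Suppose that $\omega=r/q$. The limits
\[
 x^\infty_n(t)=\lim_{m\to\infty}\bigl(x_{n+mq}(t)-mr\bigr)
\]
exist and are solutions with $x_{n+q}=x_n+r$. By equicontinuity,
$x_0^\infty$ is continuous. It also satisfies
$x_0^\infty(t+1)=x_0^\infty(t)+1$. Thus there are uncountably many
solutions of this periodic type. They form a real-analytic subset of
$\R^q$, which therefore contains a nonconstant analytic arc
$\sigma\mapsto(\xi_n(\sigma))$.

Among the functions $2\pi i\xi_n$, choose a basis $u_1,\ldots,u_k$ over
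$\mathbb Q$ modulo constants. Then $k\geq1$, and every $\Delta\xi_n$
belongs to $\CC(u_1,\ldots,u_k)$. The equation
$a\,s(\xi_n)=\Delta\xi_n$ is a quadratic equation for
$e^{2\pi i\xi_n}$ over this field. Thus the transcendence degree in
Theorem~\ref{thm:ax} is at most $k$, again a contradiction.
\end{proof}

\begin{lemma}\label{lem:uniform}
There are a finite set $\mathcal K$ of kinks, a number $\mu>0$, and an
integer $J_0$ with the following property. If $f^n(\Gamma)$ is a graph
for all $|n|\leq J_0$, then $\osc_\Gamma M_\gamma\geq3\mu$ for some
$\gamma\in\mathcal K$.
\end{lemma}

\begin{proof}
Suppose that the graph of $G$ is mapped to graphs by $f$ and $f^{-1}$.
Then
\begin{equation}\label{eq:monotone}
 x-G(x)\quad\text{and}\quad x+G(x)+a\,s(x)
\end{equation}
are nondecreasing. Hence $G$ is Lipschitz with constant $1+a$.

Consider graphs modulo integer vertical translations, with the uniform
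topology. By the Lipschitz bound, the persistent graphs form a compact
set. Lemma~\ref{lem:nondegenerate} and a finite covering give
$\mathcal K$ and $\mu$ for which the conclusion holds on a neighborhood
of this set. Now let $\Gamma_J$ be a sequence such that $f^n(\Gamma_J)$
is a graph for $|n|\leq J$. It has a convergent subsequence. The
Lipschitz bound, applied to each iterate, shows that the limit is
persistent. This gives $J_0$. If there is no persistent graph, the same
argument shows that the statement is vacuous for large $J_0$.
\end{proof}

\subsection{Fronts and the growth of area}

For a continuous function $F$ on $\T$, put
\[
 \Phi_F(x,p)=\bigl(x+p+F(x),\ p+F(x)\bigr).
\]
This map preserves the Lebesgue measure $|\cdot|$ on $\T\times\R$.
Suppose that a measurable set $A$ contains $\{p\leq-R\}$ and is
contained in $\{p\leq R\}$ for some $R$. Its signed area is
\[
 \area(A)=|A\cap\{p>0\}|-|\{p\leq0\}\setminus A|.
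\]
Since $\Phi_F$ is a vertical shear followed by a horizontal shear,
$\area(\Phi_FA)=\area(A)+\int_\T F$.

\begin{definition}
A \emph{front} is a closed set $\{p\leq G(x)\}$, where $G:\T\to\R$ and
$x-G(x)$ is nondecreasing on $\R$.
\end{definition}

The boundaries of fronts are analogous to the pseudographs of
Katznelson and Ornstein~\cite{KO}. The oscillation of $G$ is at most
one. A front is the closure of its interior, and a finite union of
fronts is a front. For a front $A$, define
\[
 T_FA=\{(x,p):(x,p')\in\Phi_FA\text{ for some }p'\geq p\}.
\]
This is again a front, because $\Phi_F(x,p-t)=\Phi_F(x,p)-(t,t)$.
Moreover,
\begin{equation}\label{eq:fold}
 \area(T_FA)=\area(A)+\int_\T F+|T_FA\setminus\Phi_FA|.
\end{equation}

Keep the notation of Section~\ref{subsec:melnikov}. Let $\mathcal K_0$
consist of $\mathcal K$ and the zero sequence. For
$\gamma\in\mathcal K_0$, put
\[
 w^\gamma_n(x)=\partial_xW(x,\gamma_n)-\partial_xW(x,0).
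\]
These functions have mean zero, and $w^0_n=0$.

\begin{lemma}\label{lem:gain}
For every sufficiently large integer $J$, there is $c_1>0$ with the
following property. Let $0<|c|\leq c_1$, and let
$\|F_n-a\,s\|_{C^1}\leq c_1$ for $|n|\leq J$. For a front $A$, put
\[
 \widehat A=\bigcup_{\gamma\in\mathcal K_0}
 T_{F_J+cw^\gamma_J}\cdots T_{F_{-J}+cw^\gamma_{-J}}A.
\]
Then
\begin{equation}\label{eq:gain}
 \area(\widehat A)\geq\area(A)+\sum_{|n|\leq J}\int_\T F_n+\mu|c|.
\end{equation}
\end{lemma}

\begin{proof}
Take $J\geq J_0$ so large that, for every $\gamma\in\mathcal K$, the
terms with $|n|>J$ in~\eqref{eq:melnikov} contribute at most $\mu/2$
in absolute value. Suppose that~\eqref{eq:gain} fails along a sequence
of data with $c\to0$ and $F_n\to a\,s$ in $C^1$. We omit the index of
this sequence. All maps commute with integer vertical translations, so
we may assume that $0\leq\area(A)\leq1$.

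Put $A_{-J}=A$ and $A_{n+1}=T_{F_n}A_n$. Since
$A_{J+1}\subset\widehat A$, formula~\eqref{eq:fold} gives
\begin{equation}\label{eq:small-folds}
 \sum_{|n|\leq J}|A_{n+1}\setminus\Phi_{F_n}A_n|<\mu|c|.
\end{equation}
Let
$g^\gamma=\Phi_{F_J+cw^\gamma_J}\circ\cdots\circ
\Phi_{F_{-J}+cw^\gamma_{-J}}$.
The sets $g^\gamma A$ lie in $\widehat A$ and have signed area
$\area(A)+\sum_n\int F_n$. Hence
\begin{equation}\label{eq:small-difference}
 |g^\gamma A\mathbin{\triangle}g^0A|<2\mu|c|
 \qquad(\gamma\in\mathcal K).
\end{equation}

\smallskip
\noindent\emph{Step 1. The limiting fronts are bounded by graphs.}
By Helly's theorem, we may assume that each $A_n$ converges in measure
to a front $A_n^\infty=\{p\leq G_n(x)\}$. By~\eqref{eq:small-folds},
the sets $A^\infty_{n+1}$ and $f(A^\infty_n)$ agree up to measure zero.
Both are closures of their interiors, so they are equal.

Fix $|n|\leq J$ and write $(X,P)=f(x,G_n(x))$. For $t\geq0$, the point
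$(X,P-t)$ belongs to $A^\infty_{n+1}$. Its preimage has angle $x+t$ and
belongs to $A^\infty_n$. Thus
\[
 x+G_n(x)+a\,s(x)=X\leq x+t+G_n(x+t)+a\,s(x+t).
\]
Both functions in~\eqref{eq:monotone} are therefore nondecreasing for
$G=G_n$, and $G_n$ is Lipschitz. Let $\Gamma=\partial A_0^\infty$. Then
$f^n(\Gamma)=\partial A_n^\infty$ is a graph for $|n|\leq J$.

Choose $\gamma\in\mathcal K$ by Lemma~\ref{lem:uniform}. Let $M$ be the
sum in~\eqref{eq:melnikov} restricted to $|n|\leq J$. This function is
smooth, and
\begin{equation}\label{eq:oscillation}
 \osc_\Gamma M\geq2\mu.
\end{equation}

\smallskip
\noindent\emph{Step 2. The flux through the limiting graph.}
Let $g_n$ be the evolution from time $0$ to time $n$ under the maps
$\Phi_{F_k}$. Thus $g_0$ is the identity and
$g_{n+1}=\Phi_{F_n}\circ g_n$ for $|n|\leq J$. Put
\[
 E=g_{-J}^{-1}A,\qquad\Theta=g_{J+1}^{-1}\circ g^\gamma\circ g_{-J}.
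\]
Then $E\to A_0^\infty$ in measure, and~\eqref{eq:small-difference}
becomes $|\Theta E\mathbin{\triangle}E|<2\mu|c|$.

Let $K_n(x,p)=(x,p+cw^\gamma_n(x))$. Since
$\Phi_{F_n+cw_n^\gamma}=\Phi_{F_n}\circ K_n$, the map $\Theta$ is the
composition of the maps $g_n^{-1}\circ K_n\circ g_n$ for $|n|\leq J$.
The maps $g_n^{\pm1}$ preserve the area form and converge to
$f^{\pm n}$ in $C^1$. Consequently, uniformly on $\T\times\R$,
\[
 \Theta=\mathrm{id}+cX_M+o(c),\qquad X_M=(-\partial_pM,\partial_xM).
\]
Let $\chi$ be a compactly supported $C^1$ function with $|\chi|\leq1$.
Since $\Theta$ preserves area,
\[
 \Bigl|\int_E(\chi\circ\Theta-\chi)\Bigr|
 =\Bigl|\int_{\Theta E}\chi-\int_E\chi\Bigr|\leq2\mu|c|.
\]
Divide by $|c|$, pass to the limit, and apply Stokes' formula. We get
\[
 \Bigl|\int_\Gamma\chi\,dM\Bigr|
 =\Bigl|\int_{A_0^\infty}X_M\cdot\nabla\chi\Bigr|\leq2\mu.
\]
The supremum over $\chi$ is the total variation of $M$ along the closed
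Lipschitz curve $\Gamma$. By~\eqref{eq:oscillation}, it is at least
$4\mu$. This contradiction proves the lemma.
\end{proof}

\subsection{Transitions between rest corridors}

Fronts give finite supersolutions whose momentum grows by a large
amount. The next lemma attaches such a sequence to two rest corridors
with slopes $0$ and $1$.

\begin{lemma}\label{lem:attach}
Let $(\underline\gamma,\overline\gamma)$ be a corridor from
Lemma~\ref{lem:thin} for the basic kink for $a$, with parameters
$\delta<1$ and $L$. Let $S\geq4L+4$, and let $z_0,\ldots,z_S$ be real
numbers. Suppose that the first $2L+2$ increments $z_n-z_{n-1}$ are at
most $-2$, and that the last $2L+2$ are at least $2$.

After adding an integer to $z$, there are an integer $0\leq m\leq S$
and a sequence $\overline x$ such that
\[
 \overline x_n=\delta\quad(n\leq0),\qquad
 \overline x_n=n-m+\delta\quad(n\geq S),\qquad
 \overline x_n\geq\max\{0,n-m\}.
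\]
For every $n$, one of the following holds:
\begin{enumerate}
\item[(a)] $\Delta\overline x_n\leq a\,s(\overline x_n)-a\delta/4$;
\item[(b)] $0<n<S$, $\overline x_n=z_n$, and
$\Delta\overline x_n\leq\Delta z_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ attain its minimum at $n_-$. Then
$2L+2\leq n_-\leq S-2L-2$. Add an integer so that $0\leq z_{n_-}<1$,
and put $\alpha_n=\overline\gamma_{n-n_-+L}$. We have
\[
 \alpha_n=\delta\quad(n\leq0),\qquad\alpha_0<z_0,\qquad
 \alpha_{n_-}=1+\delta>z_{n_-}.
\]
Let $k_-$ be the largest index in $[0,n_-)$ with
$\alpha_{k_-}\leq z_{k_-}$. Define $z'_n=\alpha_n$ for $n\leq k_-$ and
$z'_n=z_n$ for $k_-<n\leq S$. At the junction, each piece receives a
neighbor that is no larger than its original neighbor. Thus $z'$
satisfies (a) for $n\leq k_-$ and (b) for $k_-<n<S$. Also $z'\geq0$,
since $\overline\gamma\geq0$.

The sequence $z'_n-n$ decreases for $n\leq0$. It increases by at least
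one at each of its last $2L+2$ steps. It therefore attains its minimum
at some $0\leq n_+\leq S-2L-2$. Choose $m\in\Z$ with
$0\leq z'_{n_+}-n_++m<1$. Then $z'_n\geq n-m$ for all $n\leq S$. Put
$\beta_n=n-m+\overline\gamma_{n_++L-n}$. This sequence satisfies (a),
and
\[
 \beta_{n_+}>z'_{n_+},\qquad\beta_S<z'_S,\qquad
 \beta_n=n-m+\delta\quad(n\geq S).
\]
Let $k_+$ be the least index in $(n_+,S]$ with
$\beta_{k_+}\leq z'_{k_+}$. Define $\overline x_n=z'_n$ for $n<k_+$ and
$\overline x_n=\beta_n$ for $n\geq k_+$. As before, the junction does
not increase any second difference.

For $n>n_+$, we have $\beta_n\geq n-m>z'_{n_+}\geq0$. This proves the
lower bound for $\overline x$ and gives $m\leq S$. Finally,
$\delta=z'_0\geq-m$ gives $m\geq0$.
\end{proof}

We now combine the preceding lemmas. Let $\mathcal A\subset(0,\infty)$
and $\mathcal W$ be finite, and let $D\geq1$. Let $B\geq1$ bound the
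first and second partial derivatives of all members of $\mathcal W$.

\begin{lemma}\label{lem:transition}
For every $\varepsilon>0$, there are
$0<\delta\leq\min\{\varepsilon/2,1/6\}$ and $c_0,C_0>0$ such that
\begin{equation}\label{eq:margin}
 DBc_0\leq\eta,\qquad\text{where }\eta=\frac\delta4\min\mathcal A,
\end{equation}
and such that, for $0<|c|\leq c_0$, some positive integer
$S\leq C_0/|c|$ has the following property.

Let $a,b\in\mathcal A$ and $\sigma\in\{-1,1\}$. Let
$W_1,\ldots,W_d\in\mathcal W$, where $d\leq D$ and $W_1$ is admissible.
There are pairs of sequences $\underline x\leq\overline x$ and
$\underline y\leq\overline y$, and integers $m,m'$, such that:
\begin{enumerate}
\item For $n\leq0$, both pairs equal $(-\delta,\delta)$. For $n\geq S$,
they equal the rest corridors about $\sigma(n-m)$ and $m'$,
respectively.
\item The pair $(\underline y,\overline y)$ is a corridor for $b$ with
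margin $\eta$.
\item If $\underline y_n\leq y^1\leq\overline y_n$ and $|y^j|\leq\delta$
for $j\geq2$, then the force
\[
 \mathcal F(x)=a\,s(x)+c\sum_{j=1}^d\partial_xW_j(x,y^j)
\]
satisfies $\Delta\overline x_n\leq\mathcal F(\overline x_n)$ and
$\Delta\underline x_n\geq\mathcal F(\underline x_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The substitution $x\mapsto-x$ replaces $W_j(x,y)$ by $W_j(-x,y)$ and
preserves admissibility. After enlarging $\mathcal W$, it is enough to
treat $\sigma=1$.

\smallskip
\noindent\emph{Step 1. The constants.}
Apply Lemma~\ref{lem:uniform} to each of the finitely many triples
$(a,b,W_1)$. We may use one value of $\mu$ for all of them. Let
$K\geq1$ bound the cardinalities of the sets $\mathcal K$. Apply
Lemma~\ref{lem:thin} with $\theta=\mu/(4BK)$ to all their members and
to the basic kinks. Write $e^\gamma_n$ for the resulting sequences.

Put $L=\lceil\delta^{-1/2}\rceil$ and $J=L+1$. Choose
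$\delta\leq\min\{\varepsilon/2,1/6\}$ so small that all these corridors
exist, that Lemma~\ref{lem:gain} applies to $J$ for every triple, and
that
\[
 (2J+1)(D+1)B\delta\leq\frac\mu4.
\]
For the given data and $|k|\leq J$, define
\[
 r_k=B\Bigl((D+1)\delta+\sum_{\gamma\in\mathcal K}e^\gamma_k\Bigr),
 \qquad
 F_k(x)=a\,s(x)+c\sum_{j=1}^d\partial_xW_j(x,0)-|c|r_k.
\]
Then
\begin{equation}\label{eq:loss}
 \sum_{|k|\leq J}\int_\T F_k=-|c|\sum_{|k|\leq J}r_k
 \geq-\frac{\mu|c|}2.
\end{equation}
Put $Q=1+\max\mathcal A$. Choose $c_0\leq1/\mu$ so small that
\eqref{eq:margin} holds and that, for $0<|c|\leq c_0$ and all choices
of data, Lemma~\ref{lem:gain} applies and $|F_k+cw^\gamma_k|\leq Q$.
Finally, set
\[
 R=(2L+3)Q+2,\qquad N=\Bigl\lceil\frac{4R}{\mu|c|}\Bigr\rceil,\qquad
 S=(2J+1)N.
\]
Then $4L+4\leq S\leq C_0/|c|$, with $C_0$ independent of $c$.

\smallskip
\noindent\emph{Step 2. A finite supersolution.}
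Start from the front $\{p\leq-R\}$ and apply the operation
$A\mapsto\widehat A$ a total of $N$ times. By~\eqref{eq:gain}
and~\eqref{eq:loss}, each application increases the signed area by at
least $\mu|c|/2$. The final front has signed area at least $R$, so it
contains a point with $p\geq R$.

Trace this point backward through the definitions of $\widehat A$ and
$T_F$. We obtain $\gamma^0,\ldots,\gamma^{N-1}\in\mathcal K_0$. Write
each $0\leq n<S$ as
\begin{equation}\label{eq:blocks}
 n=(2J+1)\ell+J+k,\qquad0\leq\ell<N,\quad|k|\leq J,
\end{equation}
and put $\widetilde F_n=F_k+cw_k^{\gamma^\ell}$. We also obtain lifted
points $(z_n,\pi_n)$, $0\leq n\leq S$, with $\pi_0\leq-R$,
$\pi_S\geq R$, and
\[
 \pi_{n+1}\leq z_{n+1}-z_n=\pi_n+\widetilde F_n(z_n).
\]
It follows that
\begin{equation}\label{eq:supersolution}
 \Delta z_n\leq\widetilde F_n(z_n)\leq Q\qquad(0<n<S).
\end{equation}
Moreover, $z_1-z_0\leq-R+Q$ and $z_S-z_{S-1}\geq R$. By the choice of
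$R$, the sequence $z$ satisfies the hypotheses of
Lemma~\ref{lem:attach}. Let $\overline x$ and $m$ be given by that
lemma, and put
\[
 \underline x_n=\max\{0,n-m\}-\delta.
\]

\smallskip
\noindent\emph{Step 3. The corridor of the driving rotor.}
On the $\ell$th block in~\eqref{eq:blocks}, use the corridor of
$\gamma^\ell$ at the index $k$. Use $(-\delta,\delta)$ if
$\gamma^\ell=0$. Add to it the sum of the final limits of
$\gamma^0,\ldots,\gamma^{\ell-1}$. Since $J=L+1$, consecutive pieces
agree with the same rest corridor near their junction. Extend the
resulting pair by constants outside $0\leq n<S$. This defines
$(\underline y,\overline y)$ and proves (1) and (2).

\smallskip
\noindent\emph{Step 4. The inequalities for the driven rotor.}
By~\eqref{eq:margin}, we have $|\mathcal F-a\,s|\leq\eta$. The sequence
$\underline x$ is convex and takes values in $\Z-\delta$. Thus
\[
 \mathcal F(\underline x_n)\leq-\frac{a\delta}2+\eta
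 \leq0\leq\Delta\underline x_n.
\]
In case (a) of Lemma~\ref{lem:attach}, the inequality for
$\overline x_n$ follows from $\eta\leq a\delta/4$.

In case (b), write $n$ as in~\eqref{eq:blocks}. By~\eqref{eq:thin},
the distance from $y^1$ to $\gamma^\ell_k+\Z$ is at most
$2\delta+\sum_{\gamma\in\mathcal K}e_k^\gamma$. The other $d-1$ angles
are within $\delta$ of zero. Replacing $y^1$ by $\gamma^\ell_k$ and the
other angles by zero therefore changes $\mathcal F$ by at most
$|c|r_k$. Hence $\mathcal F\geq\widetilde F_n$, and
\eqref{eq:supersolution} gives
\[
 \Delta\overline x_n\leq\Delta z_n\leq\widetilde F_n(z_n)
 \leq\mathcal F(\overline x_n).\qedhere
\]
\end{proof}

\section{Prescribed momenta for two rotors}\label{sec:two}

The two rotors take turns driving each other. We concatenate the
transitions of Lemma~\ref{lem:transition} and apply
Lemma~\ref{lem:comparison} once.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
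We may assume that $a,b>0$. Apply Lemma~\ref{lem:transition} with
$\mathcal A=\{a,b\}$, $\mathcal W=\{W,W^*\}$, and $D=1$. Divide $\Z$
into consecutive \emph{stages} of $S+1$ times, one of which begins at
time zero. Use the local time $n=0,\ldots,S$ in each stage. Put
\[
 \tau=2(S+1)\leq\frac{4C_0}{|c|}.
\]
The two stages that follow the time $\ell\tau$ are assigned to the
first and the second rotor, in this order.

Consider one stage. Let $\sigma\in\{-1,0,1\}$ be the coordinate of
$k_{\ell+1}-k_\ell$ that belongs to the assigned rotor. If $\sigma=0$,
give both rotors the pair $(-\delta,\delta)$. Otherwise, give the
assigned rotor the pair $(\underline x,\overline x)$ of
Lemma~\ref{lem:transition}, and give the other rotor the corresponding
pair $(\underline y,\overline y)$. Here $W_1=W$ for the first rotor.
For the second rotor, $W_1=W^*$ and the roles of $a$ and $b$ are
exchanged.

Each of these pairs is a rest corridor about zero for $n\leq0$, and a
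rest corridor about an integer line for $n\geq S$. For each rotor and
each stage, add an integer line to its pair. Choose these lines so that
the final line of one stage is the initial line of the next. In the
stage that begins at time zero, choose lines whose slopes are the
coordinates of $k_0$. This determines all the other lines, in both time
directions. At time $\ell\tau$, their slopes are the coordinates of
$k_\ell$.

Restrict each pair to its own stage. This defines lower and upper
sequences for both rotors on all of $\Z$. They agree with the pairs of
a given stage also at the local times $-1$ and $S+1$. Thus
\eqref{eq:comparison} can be checked within each stage. Adding integer
lines changes neither the second differences nor the forces. For a
driven rotor, \eqref{eq:comparison} is part (3) of
Lemma~\ref{lem:transition}. Every other pair is a corridor with margin
$\eta$, and the coupling force is at most $\eta$ by~\eqref{eq:margin}.

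Lemma~\ref{lem:comparison} gives an orbit between the lower and upper
sequences. At the times $\ell\tau-1$ and $\ell\tau$, each angle is
within $\delta$ of its integer line. Hence
$|P_{\ell\tau}-k_\ell|_\infty\leq2\delta\leq\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:acceleration}]
Let $k_\ell$ be the coordinatewise integer part of $\ell\tau v$. Since
$\tau|v|_\infty\leq1$, Theorem~\ref{thm:two} applies to this sequence.
It gives $|P_{\ell\tau}-\ell\tau v|_\infty\leq1+\varepsilon$. The
increments $P_{n+1}-P_n$ are bounded, so $P_n-nv$ is also bounded at
the intermediate times.
\end{proof}

\begin{remark}
For the coupling~\eqref{eq:froeschle}, Lemma~\ref{lem:detect} is needed
only for $\psi(y)=\cos2\pi y-1$. This function has constant sign, so
the basic kink is sufficient.
\end{remark}

\section{Simultaneous diffusion in a network}\label{sec:network}

Many rotors can be driven in the same stage, provided that they have no
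common neighbors.

\begin{proof}[Proof of Theorem~\ref{thm:network}]
Add $1/2$ to every angle $x^i$ with $a_i<0$. This replaces the
couplings by translates from a finite set that depends only on
$\mathcal W$. We may therefore assume that
$\mathcal A\subset(0,\infty)$. Let $\delta,c_0,C_0,S$ be given by
Lemma~\ref{lem:transition}.

For each vertex $i$, choose a neighbor $\nu(i)$ such that
$W_{i\nu(i)}$ is admissible. At most $D^2$ other vertices lie within
distance two of a given vertex. A greedy coloring therefore uses
$D^2+1$ colors and puts vertices of the same color at distance at least
three. Put
\[
 \tau=(D^2+1)(S+1)\leq\frac{2(D^2+1)C_0}{|c|}.
\]
Assign the $D^2+1$ stages that follow the time $\ell\tau$ to the
colors.

In one of these stages, call a vertex $i$ \emph{active} if it has the
assigned color and $\sigma=k^i_{\ell+1}-k^i_\ell$ is nonzero. Apply
Lemma~\ref{lem:transition} with this $\sigma$, with $a=a_i$ and
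$b=a_{\nu(i)}$, and with the couplings $W_{ij}$, $j\sim i$. List
$W_{i\nu(i)}$ first. Give $i$ the pair $(\underline x,\overline x)$ and
give $\nu(i)$ the pair $(\underline y,\overline y)$. Give every
remaining vertex the pair $(-\delta,\delta)$.

The closed neighborhoods of distinct active vertices are disjoint. Thus
each vertex receives exactly one pair, and all neighbors of an active
vertex $i$ other than $\nu(i)$ are in rest corridors. Part (3) of
Lemma~\ref{lem:transition} gives~\eqref{eq:comparison} at the active
vertices. At all other vertices, it follows from the margin $\eta$
and~\eqref{eq:margin}.

Add integer lines and concatenate the stages as in
Section~\ref{sec:two}. Lemma~\ref{lem:comparison} gives a solution
of~\eqref{eq:network} with
$|p^i_{\ell\tau}-k^i_\ell|\leq2\delta\leq\varepsilon$. The graph has
entered the choice of the constants only through $D$.
\end{proof}

\section{An upper bound for the speed}\label{sec:speed}

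We use the invariant circles of the first rotor to construct a
Lipschitz first integral for it.

\begin{proof}[Proof of Theorem~\ref{thm:speed}]
We use the KAM theorem with Whitney-smooth dependence on the frequency;
see P\"oschel~\cite{Poschel} and, for maps, Shang~\cite{Shang}. It gives
$a_0>0$ and a compact set $\Omega\subset[1/4,3/4]$ of positive length
with the following property. For $|a|\leq a_0$, there is a function
$\omega:\T\times[0,1]\to\R$ that is strictly increasing in $p$,
satisfies $|\omega(x,p)-p|<1/8$, and is Lipschitz uniformly in $a$. Its
level sets at the values in $\Omega$ are invariant graphs of $f$.

Define
\[
 \mathcal I(x,p)
 =\frac{|\Omega\cap(-\infty,\omega(x,p)]|}{|\Omega|}
 \qquad(0\leq p\leq1).
\]
This function is zero near $p=0$ and one near $p=1$. Extend it by
$\mathcal I(x,p+1)=\mathcal I(x,p)+1$. The extension satisfies
$|\mathcal I-p|\leq1$ and has a Lipschitz constant $C_1$ independent
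of $a$. The map $f$ preserves each of the invariant graphs, their
integer translates, and the two sides of each. Hence
$\mathcal I\circ f=\mathcal I$.

Along an orbit of~\eqref{eq:map},
\[
 (x_{n+1},p_{n+1})=f\bigl(x_n,\ p_n+c\,\partial_xW(x_n,y_n)\bigr).
\]
Thus $\mathcal I$ changes by at most $C_1|c|\,\|\partial_xW\|_\infty$
at each step. Summing these bounds and using $|\mathcal I-p|\leq1$
proves the theorem.
\end{proof}

\end{document}
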